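\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\cO{\mathcal{O}}
\def\bG{\mathbb{G}}
\def\bA{\mathbb{A}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\bc{\mathbf{c}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{conj}[lemm]{Conjecture}
\newtheorem{qu}[lemm]{Question}

\begin{document}
\title[Residues and projective normality]{Residues and projective normality of adjoint line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
On a smooth projective curve of genus $g$, every line bundle of degree at least $2g+1$ is projectively normal. This article concerns the analogous problem for adjoint line bundles $K_X+mA$, where $X$ is a smooth complex projective variety of dimension $n$ and $A$ is ample.

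Recall that a line bundle $L$ has property $(N_0)$ if its section ring is generated in degree one. It has property $(N_p)$ if, in addition, the ideal of relations is generated by quadrics with linear syzygies up to the $p$-th step. Each of these properties requires the surjectivity of the multiplication map
$$\mu_L: H^0(X, L)\otimes H^0(X, L)\rightarrow H^0(X, 2L).$$
Green \cite{G} proved that on a curve $K_X+mA$ satisfies $(N_p)$ for $m\geq p+3$. In any dimension, if $A$ is very ample, then
\begin{itemize}
\item $K_X+mA$ satisfies $(N_p)$ for $m\geq n+1+p$, by Ein and Lazarsfeld \cite{EL};
\item its section ring is Koszul for $m\geq n+2$, by Pareschi \cite{P1}.
\end{itemize}
For an arbitrary ample line bundle there is the following prediction, which Mukai made for surfaces.

\begin{conj}\label{mukai}
If $A$ is ample and $m\geq n+2+p$, then $K_X+mA$ satisfies property $(N_p)$.
\end{conj}

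Counterexamples to this precise bound were recently given in \cite{CM}. One could still hope for a larger bound depending only on $n$ and $p$, especially when $A$ is basepoint free. In that case $K_X+mA$ is very ample for $m\geq n+2$ by Castelnuovo--Mumford regularity (see \cite[Examples 1.8.22 and 1.8.23]{Laz}). The first half of the next question goes back to Ein and Lazarsfeld \cite[Section 4]{EL}, and the second half is its weakest form.

\begin{qu}\label{question}
Let $A$ be ample and basepoint free. Does $K_X+mA$ satisfy property $(N_p)$ for $m\geq n+1+p$? Is there at least a number $m(n)$ such that it satisfies $(N_0)$ for $m\geq m(n)$?
\end{qu}

We show that both answers are negative in every dimension $n\geq 3$.

\begin{theo}\label{result}
Let $n\geq 3$ and $k\geq 1$ be integers. There exist a smooth complex projective variety $X$ of dimension $n$ and an ample and basepoint free line bundle $A$ on $X$ such that
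$$\dim\operatorname{coker}\mu_{K_X+mA}\geq k\qquad\text{for all }1\leq m\leq k.$$
The morphism defined by $|A|$ may be taken to be birational onto its image.
\end{theo}

\begin{coro}\label{corollary}
For all $n\geq 3$ and $m\geq n+2$, there is a smooth projective $n$-fold $X$ with an ample and basepoint free line bundle $A$ such that $K_X+mA$ is very ample but not projectively normal. In particular, for $n\geq 3$, Conjecture \ref{mukai} fails when $n+2+p$ is replaced by any function of $n$ and $p$.
\end{coro}

\begin{rema}
Let us compare this with earlier work.

Bangere and Lacini \cite[Theorems 1.2 and 1.4]{BL} state an affirmative answer to Question \ref{question}, together with the Koszul property for $m\geq n+2$. Theorem \ref{result} contradicts both statements when $n\geq 3$. In Remark \ref{gap} we locate the step of their argument which fails. Because of this conflict we give a proof by explicit computation in coordinates.

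The counterexamples of \cite{CM} exist in all dimensions $n\geq 2$. On the surface $S$ constructed there, $K_S+4A$ does satisfy $(N_0)$. Our construction gives no information about surfaces.

There are positive results for abelian varieties \cite{P2} and, under further hypotheses, for varieties with nef canonical bundle \cite{MR}. Global generation behaves differently from projective normality: by the recent preprint \cite{O}, $K_X+(n+1)A$ is basepoint free for every ample $A$.
\end{rema}

Our obstruction is carried by a curve in $X$. This curve consists of two copies of a curve $\overline B$ glued along a divisor, and the residue theorem on $\overline B$ imposes linear conditions on products of sections. That line bundles of low degree on double covers can fail to be projectively normal is classical (see \cite{LM} and \cite{GL}). The point is to place such a curve in a smooth threefold in such a way that some section of $2K_X$ violates these conditions. We do this on a cover of degree $11$ of a negative line bundle over a toric surface.

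Two familiar devices enter. We use power maps of the torus to make a fixed polarization negligible, as Pardini \cite{Pa} used the multiplication maps of an abelian variety. We also make $A$ ample by adding a large pullback, as in Miranda's examples \cite[Example 5.2.1]{Laz}.

\section{General results}

\subsection{Residues on two copies of a curve}
Let $\overline B$ be a smooth projective curve, possibly disconnected, and let $B\subset \overline B$ be a dense affine open subset. Let $a\in\cO(B)$ have finitely many zeros. In $B\times\bA^1$, with coordinate $x$ on the second factor, consider the curves
$$C_1=\{x=0\},\qquad C_2=\{x=-a\}.$$
A function $h$ which is regular near $C_1\cup C_2$ restricts to two regular functions on $B$, namely $h_1(u)=h(u,0)$ and $h_2(u)=h(u,-a(u))$. For a regular $1$-form $\omega$ on $B$ we put
$$\eta_\omega(h)=\sum_{z\in B}\Res_z\frac{(h_1+h_2)\,\omega}{a^2}.$$

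\begin{lemm}\label{residue}
Let $h$ and $h'$ be regular near $C_1\cup C_2$. If the form $(h_1h_2'+h_2h_1')\,\omega/a^2$ is regular at every point of $\overline B\setminus B$, then $\eta_\omega(hh')=0$.
\end{lemm}
\begin{proof}
If $z\in B$ is a zero of $a$, then $h$ is regular at $(z,0)$, and $h(u,x)-h(u,0)$ is divisible by $x$ there. Thus $(h_1-h_2)/a$ is regular on $B$, and the same holds for $h'$. It follows that
$$\frac{(h_1h_1'+h_2h_2')\,\omega}{a^2}-\frac{(h_1h_2'+h_2h_1')\,\omega}{a^2}
=\frac{h_1-h_2}{a}\cdot\frac{h_1'-h_2'}{a}\,\omega$$
is regular on $B$. So $\eta_\omega(hh')$ is the sum over $B$ of the residues of $(h_1h_2'+h_2h_1')\,\omega/a^2$. This sum is zero by the residue theorem.
\end{proof}

\subsection{Compactification}
The next lemma reduces Theorem \ref{result} to a statement about the resolution of an isolated singularity.

\begin{lemm}\label{compactify}
Let $\pi: X'\rightarrow X_0$ be a proper birational morphism of varieties with $X_0$ affine. Assume that $\pi$ is an isomorphism outside a finite set $Z\subset X_0$, and that $X'$ is smooth along $E=\pi^{-1}(Z)$. Let $D'$ be an ample and globally generated line bundle on $X'$, and let $k\geq 1$.

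Then some neighborhood of $E$ is an open subset of a smooth projective variety $X$, which carries a line bundle $A$ such that:
\begin{itemize}
\item[(1)] $A$ is ample and basepoint free, $|A|$ defines a birational morphism, and $A\simeq D'$ near $E$;
\item[(2)] for $1\leq m\leq k$, every section of $2K_X+2mA$ defined near $E$ has the same restriction to $E$ as some global section.
\end{itemize}
\end{lemm}
\begin{proof}
Since $\pi$ is proper, $Z$ has an open neighborhood $U_0$ with $\pi^{-1}(U_0)$ smooth. Thus $U_0\setminus Z$ is smooth. Take a projective closure of $X_0$ and resolve its singularities outside $U_0$. This gives a projective variety $\overline X_0\supset U_0$ which is smooth away from $Z$. Gluing $\pi^{-1}(U_0)$ to $\overline X_0\setminus Z$, we obtain a smooth variety $X$ with a proper morphism $\pi: X\rightarrow \overline X_0$.

As $X$ is smooth, $D'|_{\pi^{-1}(U_0)}$ extends to a line bundle $A_1$ on $X$. It is $\pi$-ample and $\pi$-generated, because this holds over $U_0$ and $\pi$ is an isomorphism outside $Z$. Put $A=A_1+\pi^*H$, where $H$ is a large multiple of a very ample divisor on $\overline X_0$. Then $A$ is ample, and it is the sum of a basepoint free line bundle and the pullback of a very ample one. Since $H$ is trivial near $Z$, we get (1).

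Set $\mathcal F_m=\pi_*\cO_X(2K_X+2mA_1)$. By Serre vanishing we may also assume that
$$H^0(\overline X_0,\mathcal F_m(2mH))\rightarrow H^0(Z, \mathcal F_m(2mH)\otimes\cO_Z)$$
is surjective for $1\leq m\leq k$. A section defined near $E$ gives a section of $\mathcal F_m(2mH)$ near $Z$, and its image on the right determines its restriction to $E$. This proves (2).
\end{proof}

\subsection{A toric surface}\label{toric}
We use the standard facts on toric surfaces from \cite{F}. Let
$$\bG=\{(u_1,u_2,u_3)\in(\mathbb C^*)^3\mid u_1u_2u_3=1\},\qquad
\theta=\frac{du_1}{u_1}\wedge\frac{du_2}{u_2},$$
and let $\Lambda=\{\rho\in\mathbb Z^3\mid \rho_1+\rho_2+\rho_3=0\}$. Our sign convention is that $u_i$ has a \emph{pole} of order $\rho_i$ along the toric divisor $D_\rho$ attached to a primitive vector $\rho\in\Lambda$. A pole of negative order is a zero.

On $\Lambda_{\mathbb R}$ define
$$\alpha(\rho)=12\max_i(-\rho_i),\qquad \beta(\rho)=19\max_i\rho_i.$$
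Both functions are positive away from the origin. Let $v_1=(-2,1,1)$, $v_2=(1,-2,1)$ and $v_3=(1,1,-2)$. The maximum defining $\beta$ is attained twice exactly on the rays through the $v_i$. The one defining $\alpha$ is attained twice exactly on the rays through the $-v_i$. We have
$$\alpha(v_i)=24,\quad\beta(v_i)=19,\qquad \alpha(-v_i)=12,\quad\beta(-v_i)=38.$$
Thus $3\alpha-\beta$ is positive at $v_i$ and negative at $-v_i$. The vectors $\pm v_i$ cut the plane into six sectors. On each sector $3\alpha-\beta$ is linear and vanishes along exactly one rational ray.

Fix a smooth complete fan containing these six rays and the six rays through $\pm v_i$. Let $R$ be the set of primitive generators of its rays, and let $T$ be the corresponding smooth projective toric surface. On each cone, $\alpha$ and $\beta$ are linear and $3\alpha-\beta$ does not change sign.

\begin{lemm}\label{gamma}
There are positive rational numbers $\gamma(\rho)$, $\rho\in R$, such that $\sum\gamma(\rho)D_\rho$ is ample and
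$$\gamma(v_i)=1=4\alpha(v_i)-5\beta(v_i),\qquad
\gamma(\rho)>4\alpha(\rho)-5\beta(\rho)\ \text{ for }\rho\neq v_1,v_2,v_3.$$
\end{lemm}
\begin{proof}
Put $\|\rho\|=(\frac16\sum\rho_i^2)^{1/2}$, so that $\|v_i\|=1$. Let $-c$ be the smallest coordinate of $\rho\in R$. The other two add up to $c$, so $\max_i\rho_i\geq c/2$ and $\|\rho\|\geq c/2$, with equality only if $\rho$ is one of the $v_i$. Hence
$$4\alpha(\rho)-5\beta(\rho)\leq 48c-\tfrac{95}{2}c=\tfrac c2\leq\|\rho\|,$$
and the inequality is strict for $\rho\neq v_1,v_2,v_3$.

The function which is linear on each cone and equals $\|\cdot\|$ on the rays is the gauge of a polygon inscribed in a circle. It is therefore strictly convex with respect to the fan. Strict convexity and the strict inequalities persist when the values at $\rho\neq v_1,v_2,v_3$ are replaced by nearby rational numbers.
\end{proof}

Now fix $k\geq 1$ and distinct characters $\chi_1,\ldots,\chi_k$ of $\bG$. Let $D$ be an integral divisor which is a positive multiple of $\sum\gamma(\rho)D_\rho$, so large that $\chi_i^{\pm1}\in H^0(T,D)$ for all $i$. It is effective, ample and basepoint free. Let $d$ be its largest coefficient. After these choices, take a positive integer $N$ such that
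\begin{itemize}
\item $N$ and all the numbers $N\gamma(\rho)$ are multiples of $18$;
\item $N\geq 6(2k+1)d$;
\item the $\chi_i$ have distinct restrictions to the $N$-torsion subgroup $\bG[N]$.
\end{itemize}
We consider the Laurent polynomials
$$a=u_1^{-12N}+u_2^{-12N}+u_3^{-12N},\qquad b=u_1^{19N}+u_2^{19N}+u_3^{19N}.$$

The following notation will be used near a point $z\in T\setminus\bG$. Choose a two-dimensional cone whose affine chart contains $z$. Let $\ba,\bb,\bc$ be the characters with poles of orders $N\alpha(\rho)$, $N\beta(\rho)$, $N\gamma(\rho)$ along the two divisors $D_\rho$ of this chart. Each of them is the $18$-th power of a unique character, which gives a meaning to the fractional powers below. The character $\ba$ is one of the three terms of $a$, and $\bb$ is one of the three terms of $b$. The functions
$$a'=a/\ba,\qquad b'=b/\bb$$
are regular on the chart, and each is the sum of $1$ and two nontrivial characters. Write $D_\rho^\circ$ for the open orbit of $D_\rho$. Then:
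\begin{itemize}
\item[(A)] $a'(z)=1$, unless $z$ lies on some $D_{-v_i}^\circ$;
\item[(B)] $b'(z)=1$, unless $z$ lies on some $D_{v_i}^\circ$. On that orbit $b'$ is the sum of $1$ and one nontrivial character, so its zeros there are simple.
\end{itemize}
We denote by $w$ a local equation at $z$ of the reduced boundary $T\setminus \bG$. The form $w\theta$ generates $K_T$ at $z$.

Let $B=\{b=0\}\subset\bG$, and let $\overline B$ be its closure in $T$.

\begin{lemm}\label{curve}
The curve $\overline B$ is smooth. It meets the boundary transversally, and only on the orbits $D^\circ_{v_i}$. At each point of $\overline B\setminus B$, the function $a|_B$ has a pole of order $24N$ and the Poincar\'e residue $\omega_B$ of $\theta/b$ has a pole of order $1-19N$. The function $a|_B$ has a finite and nonempty set of zeros.
\end{lemm}
\begin{proof}
At a critical point of $b$ on $\bG$ its three terms are equal, so $b\neq0$ there. Thus $B$ is smooth. The assertions on $\overline B$ follow from (B). The pole orders follow from (A) and from
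$$\frac\theta b=\frac{1}{w\bb}\cdot\frac{w\theta}{b'}.$$
Every component of $\overline B$ meets the boundary, and $a$ has a pole at each of these points. So $a$ is nonconstant on each component, and all its zeros lie in $B$.
\end{proof}

\section{The main result}

We keep the notation of Subsection \ref{toric}. On $\bG\times\bA^1$, with coordinate $x$ on the second factor, put
$$y=x+a,\qquad s=b+x^2y,\qquad t=s^3y^2,\qquad \Omega=dx\wedge\theta.$$
Let $\Theta=N\sum\gamma(\rho)D_\rho$, which is an ample divisor on $T$, and let
$$V=\Spec_T\bigoplus_{i\geq0}\cO_T(i\Theta)\,t^i$$
be the total space of $\cO_T(-\Theta)$. Over a toric chart of $T$, a fiber coordinate on $V$ is
$$\tau=\bc\,t.$$
We define $X'$ to be the normalization of $V$ in the function field of $\bG\times\bA^1$. Since $t$ is a monic polynomial of degree $11$ in $x$, the finite morphism $X'\rightarrow V$ has degree $11$, and the part of $X'$ over $\bG$ is $\bG\times\bA^1$. Let $E\subset X'$ be the preimage of the zero section, and let $D'$ be the pullback of $D$.

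We write a section of $j(K_{X'}+mD')$ as $h\,\Omega^{\otimes j}$, where $h$ is a rational function. The curves
$$C_1=\{b=x=0\},\qquad C_2=\{b=y=0\}$$
of $\bG\times\bA^1$ lie in $E$, because $s$ vanishes on the first and $y$ on the second. If the section is defined near $E$, then $h$ is regular near $C_1\cup C_2$. We can therefore apply to $h$ the functionals of Lemma \ref{residue}, and we set
$$\eta_i=\eta_{\chi_i^{-1}\omega_B}\qquad(1\leq i\leq k).$$
The number $\eta_i(h)$ depends only on the restriction of the section to $E$.

\begin{theo}\label{main}
Let $1\leq m\leq k$.
\begin{itemize}
\item[(1)] The threefold $X'$ is smooth along $E$.
\item[(2)] There are sections $H_j\,\Omega^{\otimes2}$ of $2K_{X'}+2mD'$ defined near $E$, for $1\leq j\leq k$, such that the matrix $(\eta_i(H_j))$ is invertible.
\item[(3)] If $h\Omega$ and $h'\Omega$ are sections of $K_{X'}+mD'$ defined near $E$, then $\eta_i(hh')=0$ for all $i$.
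\end{itemize}
\end{theo}

\subsection{The proof of Theorem \ref{main} (1)}\label{charts}
Only the points of $E$ over the boundary of $T$ need to be examined. Fix $z\in T\setminus\bG$ and a small neighborhood $U$ of $z$.

We shall write down some charts $W$. Each is either $U\times\bA^1$ or a hypersurface in $U\times\bA^2$. In each chart the part over $U\cap\bG$ is dense and is identified with $(U\cap\bG)\times\bA^1$ by the given substitution. The function $\tau$ will be regular, so that $W$ maps to $V$. We check that the fiber of $W\rightarrow V$ over $(z,\tau=0)$ is finite, compute its length, and verify that $W$ is smooth at its points.

For later use we also record a character $g$ such that
\begin{equation}\label{generator}
w\,\Omega/g\ \text{ generates $K_W$ at these points.}
\end{equation}
It is found as follows. If $W=U\times\bA^1$ has coordinate $\xi$ and $x=x_0(u)+g_0\xi$, then the generator is $d\xi\wedge w\theta$, and $g=g_0$. If $W$ is a hypersurface $\{\Phi(u,\xi)=\lambda S\}$ in the coordinates $(\xi,S)$, with $\lambda$ a character, then adjunction gives the generator $d\xi\wedge w\theta/\lambda$, and $g=g_0\lambda$.

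\medskip
\noindent\emph{Case I: $3\alpha(\rho)>\beta(\rho)$ for some $D_\rho$ through $z$.}
Then $3\alpha\geq\beta$ for all boundary divisors through $z$, and $a'(z)=1$ by (A). Put
$$\epsilon=(\bb/\ba^3)^{1/2},\qquad \nu=(\ba^2\bb^3\bc)^{-1/3},\qquad
\delta=\big(\ba^4/(\bb^5\bc)\big)^{1/6}.$$
The characters $\epsilon$ and $\nu$ are regular and vanish at $z$. By Lemma \ref{gamma}, $\delta$ is regular at $z$, and $\delta(z)\neq0$ if and only if $z$ lies on some $D_{v_i}^\circ$.

First substitute $x=\ba\epsilon\xi$. Then $y=\ba(a'+\epsilon\xi)$ and $s=\bb\,(b'+\xi^2(a'+\epsilon\xi))$.
\begin{itemize}
\item[$(W_1)$] Take the hypersurface $b'+\xi^2(a'+\epsilon\xi)=\nu S$. Here
$$\tau=S^3(a'+\epsilon\xi)^2,\qquad g=\ba\epsilon\nu.$$
The fiber is given by $\xi^2+b'(z)=S^3=0$ and has length $6$. If $b'(z)\neq0$, the $\xi$-derivative of the equation is nonzero on the fiber. If $b'(z)=0$, then $\xi=S=0$, and the differential of the equation is $db'$, which is nonzero by (B).
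\end{itemize}
Next substitute $y=(\bb/\ba^2)Y$, that is, $x=\ba(\epsilon^2Y-a')$. Then
$$s=\bb F,\qquad \tau=\delta^{-6}F^3Y^2,\qquad\text{where }F=b'+(a'-\epsilon^2Y)^2Y.$$
Over $z$ we have $F=b'(z)+Y$. If $\delta(z)\neq0$, we use one more chart.
\begin{itemize}
\item[$(W_2)$] Take $U\times\bA^1$ with coordinate $Y$. The fiber is given by $(b'(z)+Y)^3Y^2=0$ and has length $5$. Here $g=\bb/\ba^2$.
\end{itemize}
If $\delta(z)=0$, then $b'(z)=1$ by (B), and we use the following two charts instead of $W_2$.
\begin{itemize}
\item[$(W_3)$] Take $U\times\bA^1$ with coordinate $Y_1$, where $Y=\delta^3Y_1$. Then $\tau=F^3Y_1^2$ and $F=1$ over $z$. The fiber has length $2$, and $g=\delta^3\bb/\ba^2$.
\item[$(W_4)$] Take the hypersurface $F=\delta^2S$. Then $\tau=S^3Y^2$. The fiber is given by $Y+1=S^3=0$ and has length $3$. We have $\partial F/\partial Y=1$ there, and $g=\delta^2\bb/\ba^2$.
\end{itemize}

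\medskip
\noindent\emph{Case II: $3\alpha(\rho)\leq\beta(\rho)$ for all $D_\rho$ through $z$.}
Then $b'(z)=1$ by (B), and $a''=a/\bb^{1/3}$ is regular at $z$. The character $\kappa=(\bb^{11/3}\bc)^{-1/6}$ is regular and vanishes at $z$. Substituting $x=\bb^{1/3}\xi$, we get $y=\bb^{1/3}(\xi+a'')$ and
$$s=\bb G,\qquad \tau=\kappa^{-6}G^3(\xi+a'')^2,\qquad\text{where }G=b'+\xi^2(\xi+a'').$$
\begin{itemize}
\item[$(W_5)$] Take $U\times\bA^1$ with coordinate $Y_1$, where $\xi+a''=\kappa^3Y_1$. Then $\tau=G^3Y_1^2$ and $G=1$ over $z$. The fiber has length $2$, and $g=\kappa^3\bb^{1/3}$.
\item[$(W_6)$] Take the hypersurface $G=\kappa^2S$. Then $\tau=S^3(\xi+a'')^2$ and $g=\kappa^2\bb^{1/3}$. The fiber is given by $\xi^2(\xi+a''(z))=-1$ and $S^3=0$, and has length $9$.
\end{itemize}
We check that $W_6$ is smooth at a point of this fiber. The differential of its equation there is $dG$, and $\xi\neq0$. Suppose that $\partial G/\partial\xi=\xi(3\xi+2a'')$ vanishes. Then $a''(z)\neq0$, so $z\in D_\rho^\circ$ for one of the six rays on which $3\alpha=\beta$. On this orbit $a'=b'=1$, and $a''=\ba/\bb^{1/3}$ is a nontrivial character. The derivative of $G$ along the orbit is thus $\xi^2da''\neq0$.

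\medskip
By Zariski's main theorem, near each of the points found above the chart is an open subset of $X'$. Points from different charts are different points of $X'$:
\begin{itemize}
\item $x/\ba$ takes the value $0$ at the points of $W_1$ and the value $-1$ at those of $W_2$, $W_3$ and $W_4$;
\item $Y$ takes the value $0$ at the point of $W_3$ and $-1$ at that of $W_4$;
\item $\xi+a''$ vanishes at the point of $W_5$ and not at those of $W_6$.
\end{itemize}
A quasi-finite morphism between smooth threefolds is flat, so the lengths we computed are sums of local degrees of $X'\rightarrow V$. In all cases they add up to
$$6+5=6+2+3=2+9=11.$$
Every point of $X'$ over $(z,0)$ has positive local degree, and the total degree is $11$. So there are no further points, and (1) follows. \qed

\subsection{The proof of Theorem \ref{main} (2)}
Define a Laurent polynomial $J$ by $da\wedge db=J\theta$. We claim that $yJ\,\Omega^{\otimes2}$ is a regular section of $2K_{X'}$ near $E$. This is clear over $\bG$. By (\ref{generator}), it remains to see that $yJg^2/w^2$ is regular on each chart.

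The invariant vector fields of $\bG$ are regular on $T$ and multiply characters by constants. Hence $J\in\ba\bb\,\cO_U$. The formulas of Subsection \ref{charts} then show that $yJg^2$ is a regular function times the character in the following table. For $W_2$ we use that $\delta$ is a unit.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
\text{chart}&\text{character}&\text{pole order along }D_\rho\\ \hline
W_1&\ba\bb^2\nu^2&-\frac N3(\alpha+2\gamma)\\
W_2,\ W_3,\ W_4&\ba^{-5}\bb^4\delta^4&\frac N3(2\beta-7\alpha-2\gamma)\\
W_5,\ W_6&\ba\bb^2\kappa^4&\frac N3(3\alpha-\frac43\beta-2\gamma)
\end{array}
$$
For the divisors through $z$ we have $\beta\leq3\alpha$ in the second row and $\beta\geq3\alpha$ in the third. So each pole order is at most $-\frac N3(\alpha+2\gamma)\leq-2$. The character is therefore divisible by $w^2$, which proves the claim.

Put $H_j=\chi_jyJ$. Since $\chi_j\in H^0(T,D)\subset H^0(T,2mD)$, the form $H_j\,\Omega^{\otimes 2}$ is a section of $2K_{X'}+2mD'$ near $E$. We have $y=a$ on $C_1$ and $y=0$ on $C_2$. Moreover $J\omega_B=\pm da$ on $B$. Hence
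$$\eta_i(H_j)=\pm\sum_{z\in B}\Res_z\Big(\frac{\chi_j}{\chi_i}\,\frac{da}{a}\Big)
=\pm\sum_{z\in B}\ord_z(a|_B)\,\frac{\chi_j}{\chi_i}(z).$$
For $i=j$ this is nonzero by Lemma \ref{curve}. The divisor of $a|_B$ is invariant under translation by $\bG[N]$. For $i\neq j$ the character $\chi_j/\chi_i$ is nontrivial on this group, so the sum vanishes. The matrix is thus diagonal and invertible. \qed

\subsection{The proof of Theorem \ref{main} (3)}
Let $z\in\overline B\setminus B$. By Lemma \ref{curve}, $z$ lies on some $D_{v_l}^\circ$, and $w$ is a local parameter of $\overline B$ at $z$. We are in Case I with $\delta(z)\neq0$, and
$$(\alpha,\beta,\gamma)(v_l)=(24,19,1).$$
The closure of $C_1$ is given in $W_1$ by $b'=\xi=S=0$, and the closure of $C_2$ is given in $W_2$ by $b'=Y=0$. Both map isomorphically to $\overline B$ near $z$.

The character $1/g$ has a pole of order
$$N\Big(-\alpha+\frac{3\alpha-\beta}2+\frac{2\alpha+3\beta+\gamma}3\Big)=\frac{227}6N$$
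for $W_1$, and of order $N(2\alpha-\beta)=29N$ for $W_2$. By (\ref{generator}), the function $hg\,w^{md-1}$ is regular at the points of $E$ over $z$. So the pole orders of $h_1$ and $h_2$ at $z$ are at most
$$\frac{227}6N+md-1\qquad\text{and}\qquad 29N+md-1$$
respectively. The same bounds hold for $h'$, and $\chi_i^{-1}$ has a pole of order at most $d$. Using Lemma \ref{curve}, we find that the pole order of
$$\frac{(h_1h_2'+h_2h_1')\,\chi_i^{-1}\omega_B}{a^2}$$
at $z$ is at most
$$\Big(\frac{227}6+29-19-48\Big)N+(2m+1)d-1=-\frac N6+(2m+1)d-1.$$
This is negative, because $N\geq6(2k+1)d$. Lemma \ref{residue} now gives $\eta_i(hh')=0$. \qed

\begin{rema}
We can now explain the exponents. At $v_l$ we need $\gamma=4\alpha-5\beta$ for the chart $W_2$, and we need $\gamma>0$. With this value of $\gamma$, the coefficient of $N$ in the last display is $(15\alpha-19\beta)/6$, and it has to be negative. So $\alpha(v_l)/\beta(v_l)$ must lie between $5/4$ and $19/15$, and we took $24/19$.
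\end{rema}

\subsection{The proof of Theorem \ref{result}}
Suppose first that $n=3$. Since $\Theta$ is ample, the morphism
$$V\rightarrow V_0=\Spec\bigoplus_{i\geq0}H^0(T,i\Theta)$$
is proper, contracts the zero section to the vertex, and is an isomorphism elsewhere. Let $X'\rightarrow X_0\rightarrow V_0$ be the Stein factorization. Then $X_0$ is affine, and $X'\rightarrow X_0$ is an isomorphism outside a finite set whose preimage is $E$. The line bundle $D'$ is globally generated, and it is ample because $X'\rightarrow T$ is affine. By Theorem \ref{main} (1) we can apply Lemma \ref{compactify}. Let $(X,A)$ be the resulting pair.

Fix $1\leq m\leq k$. Restriction to a neighborhood of $E$ gives a linear map
$$(\eta_1,\ldots,\eta_k): H^0(X,2K_X+2mA)\rightarrow\mathbb C^k.$$
It is surjective by Theorem \ref{main} (2) and Lemma \ref{compactify} (2). It vanishes on the image of $\mu_{K_X+mA}$ by Theorem \ref{main} (3). Hence the cokernel of $\mu_{K_X+mA}$ has dimension at least $k$.

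For $n>3$, take an abelian variety $P$ of dimension $n-3$ with a very ample line bundle $A_P$, and consider $(X\times P,\,A\boxtimes A_P)$. By the K\"unneth formula its multiplication map is $\mu_{K_X+mA}\otimes\mu_{mA_P}$. The cokernel of this map surjects onto
$$\operatorname{coker}\mu_{K_X+mA}\otimes H^0(P,2mA_P),$$
so it again has dimension at least $k$. \qed

\medskip
Corollary \ref{corollary} follows by taking $k=m$.

\begin{rema}\label{gap}
We refer here to the arXiv version of \cite{BL}. Let $L=K_X+mA$ with $m\geq n+1$, and let $X\rightarrow\mathbb P^n$ be a finite morphism defined by sections of $A$. The argument of \cite{BL} factors $\mu_L$ as
$$H^0(X\times X,L\boxtimes L)\rightarrow H^0(X\times_{\mathbb P^n}X,L\boxtimes L)\rightarrow H^0(X,2L).$$
The first map is surjective, as is shown there with Beilinson's resolution of the diagonal and Kodaira vanishing. The surjectivity of the second map is asserted in \cite[Subsection 5.4]{BL}, and it is this assertion which fails in our examples.

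The argument given for it passes to a Galois closure $\widetilde X$ and descends by traces. However, the trace for $\widetilde X\times\widetilde X\rightarrow X\times X$ sums over pairs of elements of $\mathrm{Gal}(\widetilde X/X)$, whereas the trace on the diagonal sums over single elements. In general these traces do not commute with restriction to the diagonal, even up to a constant.
\end{rema}

\begin{thebibliography}{Laz}

\bibitem[BL]{BL} P. Bangere and J. Lacini, \emph{Syzygies of adjoint linear series on projective varieties}, arXiv:2302.02517.

\bibitem[CM]{CM} \emph{Counterexamples to Mukai's conjecture on syzygies of algebraic varieties}, preprint, arXiv:2612.39869.

\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. \textbf{111} (1993), 51--67.

\bibitem[F]{F} W. Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Stud. 131, Princeton University Press, 1993.

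\bibitem[G]{G} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem[GL]{GL} M. Green and R. Lazarsfeld, \emph{On the projective normality of complete linear series on an algebraic curve}, Invent. Math. \textbf{83} (1986), 73--90.

\bibitem[LM]{LM} H. Lange and G. Martens, \emph{Normal generation and presentation of line bundles of low degree on curves}, J. Reine Angew. Math. \textbf{356} (1985), 1--18.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MR]{MR} J. Mukherjee and D. Raychaudhury, \emph{On the projective normality and normal presentation on higher dimensional varieties with nef canonical bundle}, arXiv:1810.06718.

\bibitem[O]{O} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Pa]{Pa} R. Pardini, \emph{The Severi inequality $K^2\geq4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. \textbf{159} (2005), 669--672.

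\bibitem[P1]{P1} G. Pareschi, \emph{Koszul algebras associated to adjunction bundles}, J. Algebra \textbf{157} (1993), 161--169.

\bibitem[P2]{P2} G. Pareschi, \emph{Syzygies of abelian varieties}, J. Amer. Math. Soc. \textbf{13} (2000), 651--664.

\end{thebibliography}
\end{document}
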